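# Just-likely intersections on Shimura varieties in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generically ordinary curve in $\mathcal A_g$ over $\overline{\mathbb F}_p$ meets the prime-to-$p$ Hecke translates of any generically ordinary divisor in infinitely many points. In particular, a non-isotrivial ordinary abelian fourfold over a global function field is geometrically isogenous to a Jacobian at infinitely many places. The theorem holds on every Shimura variety of Hodge type with irreducible symmetric domain, at odd primes of good reduction. We also prove the just-likely intersection conjecture in all dimensions for ball quotients and odd-dimensional orthogonal Shimura varieties, and we show that it fails for $\mathcal A_{16}$.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. Let $(G,\mathfrak X)$ be a Shimura datum of Hodge type with $G^{\rm ad}$ simple over $\mathbb Q$. Fix a Hodge embedding with a self-dual lattice for which $G$ extends to a reductive group over $\mathbb Z_p$, and a neat level $K^pG(\mathbb Z_p)$. Let $X/k$ be the special fibre of the integral canonical model [Ki], and put $N=\dim X$. We assume $p>2$ unless $X$ is a Siegel modular variety. Subvarieties are irreducible.

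**Conjecture** ([AHS, Conjecture 1]). *Let $C,D\subset X$ be generically ordinary subvarieties with $\dim C+\dim D=N$. Then the pairs $(x,y)$ with $A_x$ isogenous to $A_y$ are Zariski dense in $C\times D$.*

### Earlier results

The previously known cases are as follows; see also the introduction of [JSY].

- When $D$ is a point, this is the ordinary Hecke orbit theorem of Chai [Ch1] and van Hoften [vH].
- Chai and Oort [CO] treated curves in a product of two modular curves. Asvin G. [As] treated higher products.
- Maulik, Shankar and Tang [MST1, MST2] and Tayou [Ta] proved that an ordinary curve in an orthogonal Shimura variety meets the *special* divisors at infinitely many points. Jiang, Shankar and Yang [JSY] extended this to many non-ordinary curves.
- Asvin G., He and Shankar [AHS] treated two proper curves, one of them ample, on a Hilbert modular surface at a split prime.

For positive-dimensional $C$ and $D$, these proofs use either a product structure or the moduli interpretation of a special divisor. Over $\mathbb C$, Tayou and Tholozan [TT] proved the analogue for $\mathcal A_g$ when $\dim C\le2$.

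### New results

**Theorem A.** *Suppose that the symmetric domain $\mathfrak X$ is irreducible, or that $X$ is a Hilbert modular surface and $p$ is split. Let $C\subset X$ be a curve and $D\subset X$ a divisor, both generically ordinary. Then the pairs related by a prime-to-$p$ Hecke correspondence are Zariski dense in $C\times D$.*

There is no hypothesis of properness, ampleness or large monodromy. The theorem applies to $\mathcal A_g$ for all $g$ and $p$. It gives the ordinary function field case of the application proposed in [AHS].

**Corollary B.** *Let $A$ be a non-isotrivial ordinary abelian fourfold over a global function field. At infinitely many places, the reduction of $A$ is geometrically isogenous to the Jacobian of a smooth curve of genus $4$.*

Indeed, after a finite extension and an isogeny, $A$ defines a curve in $\mathcal A_4$. Jacobians of smooth curves form a dense open subset of a generically ordinary divisor [FG].

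**Theorem C.** *The conjecture holds in each of the following cases.*

1. *$\mathfrak X$ is a complex ball.*
2. *$\mathfrak X$ is the domain of $\mathrm{SO}(N,2)$, with $N\ge3$ and $\dim C\ne N/2$.*
3. *$\mathfrak X$ is a Siegel space and $\min(\dim C,\dim D)\le2$.*

Some restriction is necessary.

**Proposition D.** *If $p\equiv1\pmod5$, then $\mathcal A_{16}$ contains generically ordinary subvarieties of complementary dimension with no isogenous pair of points.*

We do not treat number fields, other reducible domains, or the remaining dimensions under a monodromy hypothesis.

### Method

To an ordinary abelian variety over a valued field we attach a matrix $\xi_A$. It transforms linearly under isogenies, and its norm is comparable to the valuation of the Hasse invariant. On a product of two Igusa towers, $\|\xi_A-\xi_B\|$ behaves like a canonical height. It is approximated, up to constants, by nef divisors, and it vanishes on every prime-to-$p$ Hecke correspondence.

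If this height is big on $C\times D$, Siu's inequality forces Hecke correspondences to approach the generic point of $C\times D$. A contraction argument in Serre–Tate coordinates then produces actual intersection points. No intersection multiplicity at a supersingular point has to be computed.

Several ideas are borrowed. Growth conditions on Witt vectors come from the work of de Jong and Kedlaya on slope filtrations. The use of Siu's inequality follows Yuan's proof of equidistribution [Yu]. Section 6 imitates the Kaimanovich–Vershik entropy inequality. Section 7 adapts Galligo's theorem on generic initial ideals and the unequal Frobenius twists of [CO, AHS].

Throughout, $\kappa$ is a positive constant that may change from line to line, and $\asymp$ means equality up to such constants.

## 2. Standard facts

By the Hecke orbit theorem we may assume $0<\dim C<N$. We take $C$ and $D$ closed in the ordinary locus $X^\circ$. After shrinking $K^p$, there is a finite map from $X$ to a fine Siegel moduli space $\mathcal A$.

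Since $X^\circ\ne\emptyset$, the Hodge cocharacter $\mu$ can be defined over $\mathbb Z_p$. It gives a grading $\mathbb Z_p^{2g}=T_0\oplus T_1$. Let $M$ be its centralizer, and write
$$\operatorname{Lie}G_{\mathbb Q_p}=\mathfrak n^-\oplus\operatorname{Lie}M_{\mathbb Q_p}\oplus\mathfrak n,\qquad \mathfrak n\subset\operatorname{Hom}(T_0,T_1)_{\mathbb Q}.$$
Then $\dim\mathfrak n=N$, and the trace pairs $\mathfrak n$ and $\mathfrak n^-$ perfectly. We normalize $\mu(t)$ to act on $\mathfrak n$ by $t$. Let $\mathfrak n_0$ be the lattice of integral elements of $\mathfrak n$. If $\mathfrak X$ is irreducible, $\mathfrak n$ is an absolutely irreducible representation of $M$.

**(F1) The Igusa tower** [HK, KS]. The Dieudonné crystal on $X$ carries tensors that define $G$. There is a profinite étale $K^p\times M(\mathbb Z_p)$-torsor $\mathrm{Ig}\to X^\circ$. On it, the étale and multiplicative parts of $A[p^\infty]$ are identified with $T_0\otimes\mathbb Q_p/\mathbb Z_p$ and $T_1\otimes\mu_{p^\infty}$, compatibly with the tensors.

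The group $G(\mathbb A_f^p)$ acts on $\mathrm{Ig}$ through prime-to-$p$ quasi-isogenies that respect these identifications. The group $M(\mathbb Q_p)$ acts on the perfection of $\mathrm{Ig}$, and there is a quasi-isogeny $A_z\to A_{mz}$ inducing $m$. Write $\mathrm{Ig}_n\to X^\circ$ for the $M(\mathbb Z/p^n)$-torsor.

**(F2) Serre–Tate coordinates** [No, SZ]. Locally on $\mathrm{Ig}_n$, the Kummer class of the extension $A[p^n]$ is a section $q$ of $\mathfrak n_0\otimes\mathcal O^\times/(\mathcal O^\times)^{p^n}$. As $\chi$ runs through a basis of $\mathfrak n_0^\vee$, representatives of the $q_\chi$ are étale coordinates.

In the limit, these identify the formal neighbourhood of any geometric point of $\mathrm{Ig}$ with $\widehat T=\mathfrak n_0\otimes\widehat{\mathbb G}_m$. In particular, $X^\circ\to\mathcal A$ is unramified.

**(F3) Every $G(\mathbb A_f^p)$-orbit in $\mathrm{Ig}(k)$ is Zariski dense.** Its image in $X^\circ$ is dense [Ch1, vH], so its closure contains a component of $\mathrm{Ig}$. By [KS, Theorem A], $H^0(\mathrm{Ig},\overline{\mathbb Q}_\ell)$ is a sum of distinct automorphic characters of finite order. By weak approximation, only the trivial one is trivial on $G(\mathbb A^p_f)$. Hence all orbits in $\pi_0(\mathrm{Ig})$ are dense.

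**(F4) Compactifications** [FC, MP]. Since $N\ge2$, the minimal compactification gives a normal projective compactification of $X$ with boundary of codimension at least $2$.

The space $\mathcal A$ has a smooth projective toroidal compactification $\overline{\mathcal A}$ with normal crossings boundary. Covers of prime-to-$p$ level are tamely ramified along this boundary. The space $\overline{\mathcal A}$ maps to the Satake compactification $\mathcal A^*$, and prime-to-$p$ Hecke correspondences extend to Satake compactifications.

## 3. A linear invariant at infinity

Let $L\supset k$ be a complete algebraically closed field with a real valuation $v=-\log|\cdot|$. For an ordinary abelian variety $A/L$, write
$$A[p^\infty]=(T_0A\otimes\mathbb Q_p/\mathbb Z_p)\oplus(T_1A\otimes\mu_{p^\infty}).$$
Let $h(A)\ge0$ be the valuation of the Hasse invariant of its semi-abelian model over $\mathcal O_L$.

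**Proposition 3.1.** *There are an ultrametric normed $\mathbb Q_p$-vector space $\mathcal B_L$ and elements*
$$\xi_A\in\operatorname{Hom}(T_1A,T_0A)\otimes\mathcal B_L,$$
*natural in $L$, with the following properties.*

1. *For a homomorphism $f:A\to A'$, we have $T_0f\circ\xi_A=\xi_{A'}\circ T_1f$.*
2. *The largest norm $\|\xi_A\|$ of a matrix entry satisfies $\|\xi_A\|\asymp h(A)$, with constants depending only on $p$ and $\dim A$.*
3. *If $z\in\mathrm{Ig}(L)$ lies over $X(\mathcal O_L)$, then $\xi_{A_z}\in\mathfrak n^-\otimes\mathcal B_L$.*

*Proof.* **The space.** Let $\mathbb W$ denote Witt vectors, with Frobenius $\sigma$. For $x=\sum p^j[x_j]\in\mathbb W(L)$, put
$$w_n(x)=\max_{j\le n}\log^+|x_j|,\qquad \|x\|=\limsup_n p^{-n}w_n(x).$$
For $|a|\ge1$, the inequality $w_n(x)\le\log|a|$ means that $x\in[a]\mathbb W(\mathcal O_L)+p^{n+1}\mathbb W(L)$. Hence
$$w_n(x+y)\le\max(w_n(x),w_n(y)),\qquad w_n(xy)\le w_n(x)+w_n(y).$$
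Also $w_n(\sigma x)=p\,w_n(x)$ and $w_{n+1}(px)=w_n(x)$. If $x_0\neq0$, the geometric series gives
$$w_n(x^{-1})\le(n+1)\big(w_n(x)+\log^+|x_0^{-1}|\big).\tag{3.1}$$

Extend $\|\cdot\|$ to $\mathbb W(L)[1/p]$ by $\|px\|=p^{-1}\|x\|$. Let $\mathcal B_L$ be the space of elements of finite norm modulo those of norm zero.

Take the ring of elements for which $w_n$ grows at most polynomially, and invert $p$. By (3.1), the result is a field $\mathcal E$. Its elements have norm zero.

**Good reduction.** Let $\mathbb D$ be the covariant Dieudonné module of $A[p^\infty]$ over $\mathbb W(\mathcal O_L)$. The maps
$$T_0A\otimes\mathbb Q_p/\mathbb Z_p\to A[p^\infty]\to T_1A\otimes\mu_{p^\infty}$$
extend over $\mathcal O_L$, because $A[p^n]$ and its dual are finite. They induce
$$T_0A\otimes\mathbb W(\mathcal O_L)\xrightarrow{\ i\ }\mathbb D\xrightarrow{\ \pi\ }T_1A\otimes\mathbb W(\mathcal O_L),$$
which becomes a short exact sequence over $\mathbb W(L)$. The operator $\mathsf F$ is $p\sigma$ on the left and $\sigma$ on the right.

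Modulo $p$, the map $\pi$ factors through a square matrix $\Pi$ on $\mathbb D/\mathsf V\mathbb D$. If $\mathsf A$ is the Hasse–Witt matrix on this quotient, then $\Pi\mathsf A=\Pi^{(p)}$. So the least valuation of a maximal minor of $\pi\bmod p$ is $\asymp h(A)$.

The same holds for $i$ by duality. Indeed, up to Frobenius twist, the Hasse ideals of $A$ and $A^\vee$ are both generated by the determinant of $\operatorname{im}\mathsf F\oplus\operatorname{im}\mathsf V\to\mathbb D/p$.

Cramer's rule and (3.1) now give a right inverse $s'$ of $\pi$ and a left inverse $j$ of $i$ over $\mathbb W(L)$, with
$$w_n(s'),\ w_n(j)\le\kappa(n+1)h(A).$$
The multiplicative part of $A[p^\infty]$ over $L$ gives a canonical right inverse $s$ of $\pi$. Its columns satisfy $\mathsf Fs=s$ and $\mathsf Vs=ps$. Write
$$s=s'+iy,$$
and define $\xi_A$ to be the class of the matrix $y$.

Put $x=j(\mathsf Fs'-s')$. Then $y=x+p\sigma y$, so $y=\sum_{e\ge0}p^e\sigma^ex$. Therefore
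$$w_n(y)\le\max_{e\le n}\kappa p^e(n-e+1)h(A)\le\kappa p^nh(A).$$
This shows that $\xi_A$ is defined and gives the upper bound in (2).

The equation $\mathsf Vs=ps$ gives $w_n(s)\le p^{-1}w_{n+1}(s)$. Hence $\|y\|\ge\|s\|\ge w_0(s)$. Since $\pi s=1$, the Cauchy–Binet formula gives $w_0(s)\ge\kappa^{-1}h(A)$. This proves (2).

Replacing $s'$ by any right inverse defined over $\mathcal E$ changes $y$ by a matrix over $\mathcal E$. Homomorphisms commute with $i,\pi,s$ and have matrices over $\mathbb W(\mathcal O_L)$. This proves (1).

For (3), the crystalline tensors define a form $G'$ of $G$ over $\mathcal E$. The subspace $\operatorname{im}i$ is defined over $\mathcal E$. The cocharacters of $G'$ splitting this filtration form a torsor under a unipotent group, so one of them is defined over $\mathcal E$. Use it to choose $s'$. Over $\mathbb W(L)[1/p]$ the unipotent group is $1+\mathfrak n^-$, and the splitting $s$ comes from $\mu$. Thus $y\in\mathfrak n^-\otimes\mathbb W(L)[1/p]$.

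**General reduction.** Let $B$ be the abelian part of the Raynaud extension of $A$ [BL]. Then $A[p^\infty]$ has a functorial filtration with a multiplicative subgroup, middle quotient $B[p^\infty]$, and étale top quotient. So there are a surjection $T_1A\to T_1B$ and a saturated injection $T_0B\to T_0A$.

Define $\xi_A$ by composing $\xi_B$ with these maps. This is functorial, and $\|\xi_A\|=\|\xi_B\|$. Finally $h(A)=h(B)$, since the Hasse invariant of a torus is a unit. ∎

## 4. Numerical dimension

Let $S$ be an integral affine variety of dimension $e$ over a field $k_1\supset k$, and let $A/S$ be an ordinary abelian scheme. Let $S^+$ be the normalization of $S$ in an algebraic closure $F$ of its function field. An integral closed subscheme of $S^+$ has the form $S'^+$, where $S'$ is its image in $S$.

The scheme $S^+$ is perfect and simply connected. So $T_0A$ and $T_1A$ are constant on it, and $A[p^\infty]$ splits. Every pair of lattices in $(T_0A)_{\mathbb Q}$ and $(T_1A)_{\mathbb Q}$ therefore defines an isogenous abelian scheme over $S^+$.

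A *valued point* is a point of $S^+$ with a real valuation on its residue field that is trivial on $k_1$. Fix affine coordinates $z_i$ on $S$, and define a function on valued points by
$$H=\max_i\log^+|z_i|.$$
For $x\in\operatorname{Hom}(T_0A,T_1A)_{\mathbb Q}$, put $\xi(x)=\operatorname{tr}(x\xi_A)$. For a subspace $W$ of this vector space, put
$$u_W=\max\{\|\xi(x)\|:x\in W\text{ integral}\}.$$
Then $u_{W+W'}\asymp u_W+u_{W'}$.

In §§4–5, a *divisor* is a $\mathbb Q$-Cartier divisor on a normal projective model of a finite subextension of $F$, taken up to pullback. We identify it with the function sending a valuation of $F$ to the valuation of a local equation. The maximum of two divisors is again a divisor. Intersection numbers are divided by the degree of the extension. Intersection numbers of nef divisors are monotone in each argument.

The function $H$ is a big and nef divisor. For an ordinary abelian scheme $A'/S^+$, the function $h(A')$ is a nef divisor. Indeed, $A'$ extends to a semi-abelian scheme on some model [De], its Hodge line bundle $\omega$ is nef [FC, V.2], and the Hasse invariant is a section of $\omega^{p-1}$. This divisor is supported at infinity, so $h(A)\le\kappa H$ at all valued points. These descriptions are compatible with restriction to subvarieties.

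**Lemma 4.1.** *There are positive rational combinations $u_n$ of functions $h(A')$ such that, at all valued points,*
$$u_W\le u_n\le\kappa(u_W+p^{-n}H).$$
*The constant is independent of $n$ and $W$.*

*Proof.* Let $x$ belong to a basis of the integral elements of $W$. Write $x=\sum_{i=1}^g a_i\otimes b_i$ with $a_i\in T_1A$ and $b_i\in(T_0A)^\vee$. On $B=A^g$, the vectors $a=(a_i)$ and $b=(b_i)$ satisfy $\xi_B(a\otimes b)=\xi_A(x)$.

Define $B_n$ by adjoining $p^{-n}a$ to $T_1B$ and $p^{-n}b$ to $(T_0B)^\vee$. Proposition 3.1(1) gives
$$p^{2n}\|\xi_A(x)\|\le\|\xi_{B_n}\|\le\max\big(p^{2n}\|\xi_A(x)\|,\ p^n\|\xi_A\|\big).$$
By Proposition 3.1(2), we may take for $u_n$ a fixed multiple of the sum of $p^{-2n}h(B_n)$ over the basis. ∎

Define $r(W)$ to be the largest $j\le e$ such that
$$\inf\{E^jH^{e-j}:E\text{ a nef divisor},\ E\ge u_W\}>0.$$
Any big and nef divisor can replace $H$ here. So $r(W)$ depends only on $F/k_1$ and on $u_W$ up to $\asymp$.

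Every $E$ in the definition satisfies $u_n\le\kappa(E+p^{-n}H)$. Hence $u_n^jH^{e-j}$ is bounded away from zero if $j\le r(W)$, and tends to zero otherwise. In particular, extending the constant field does not change $r$.

Applying the definition to $E+\epsilon H$ gives the following stability property.

**(4.1)** *Given $j\le r(W)$ and $\kappa$, there are $\epsilon,\delta>0$ such that every nef $E$ with $u_W-\epsilon H\le E\le\kappa H$ satisfies $E^jH^{e-j}\ge\delta$.*

Call an integer-valued function $r$ on the subspaces of a $\mathbb Q_p$-vector space a *rank function* if $r(0)=0$ and $r$ is monotone, lower semicontinuous on each Grassmannian, and submodular:
$$r(W+W')+r(W\cap W')\le r(W)+r(W').$$

**Lemma 4.2.** *The function $r$ is a rank function. On a product of two bases, it satisfies $r(W\oplus W')=r(W)+r(W')$.*

*Proof.* If $W$ and $W'$ are congruent modulo $p^b$, then $|u_W-u_{W'}|\le\kappa p^{-b}H$. So (4.1) gives semicontinuity.

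For submodularity, let $u_n,u_n',u_n''$ approximate $u_W,u_{W'},u_{W\cap W'}$. The polynomials
$$(t_1u_n+t_2u_n'+t_3u_n''+t_4H)^e$$
have bounded coefficients. Let $P$ be a subsequential limit. Volume polynomials of nef divisors are Lorentzian, and so are their limits [BH, Theorems 2.25 and 4.6]. In particular, the support of $P$ is the set of integral bases of a polymatroid. Thus the total degree of $P$ in a set of variables is a submodular function of that set.

For a subset of $\{t_1,t_2,t_3\}$, this degree is the value of $r$ on the sum of the corresponding subspaces. This is because the remaining divisors are bounded by $\kappa H$. Now use the sets $\{t_1,t_3\}$ and $\{t_2,t_3\}$.

The last assertion follows by expanding intersection numbers on a product. ∎

**Lemma 4.3.** *Let $S'^+\subset S^+$ be integral and closed, with rank function $r'$. Then $r'\le r$.*

*Suppose moreover that $S'$ has codimension one and that $0\ne f\in\mathcal O(S)$ vanishes on it. For an integer $b\ge0$, put $\Delta=\max(0,\operatorname{div}f-bH)$. If $j\le r'(W)$, then*
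$$\inf_n\ u_n^j\cdot\Delta\cdot H^{e-1-j}>0.$$

*Proof.* We prove the second assertion first. Replace $S$ by a finite normal cover on which $T_0A/p^a$ and $T_1A/p^a$ are constant, with $a$ large. The group $\operatorname{Aut}(S^+/S)$ is transitive on the subschemes above $S'$, and it changes $u_W$ by at most $\kappa p^{-a}H$. By (4.1), we have $u_n^jH^{e-1-j}\ge\delta$ on each of these subschemes, with $\delta>0$ independent of $n$.

Take a model of degree $d$ over $S$ that carries $u_n$ and $\Delta$. Let $Y_i$ be the components of $\Delta$ dominating $S'$, with multiplicities $m_i$. Then
$$\sum m_i\deg(Y_i/S')=d\operatorname{ord}_{S'}f\ge d.$$
The other components contribute nonnegatively, by nefness. So the normalized intersection number is at least $\delta$.

Since $\Delta\le\operatorname{div}f+\kappa H$, this gives $r'\le r$ in codimension one. The general case follows along a chain of subvarieties. ∎

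A *lift* of a subvariety $C\subset X^\circ$ is an irreducible component $\widetilde C$ of its preimage in $\mathrm{Ig}$. For an affine open $S\subset C$, the scheme $S^+$ maps onto the part of $\widetilde C$ above $S$. So $\widetilde C$ determines a rank function $r_C$ on $\mathfrak n$.

Similarly, a product of lifts determines a rank function on a direct sum of copies of $\mathfrak n$. On two factors, $\xi(x,x')=\xi_A(x)+\xi_B(x')$.

**Lemma 4.4.** *We have $r_C(\mathfrak n)=\dim C$.*

*Proof.* The Hodge bundle is big on $C$. By Proposition 3.1(2), the whole space $\operatorname{Hom}(T_0,T_1)_{\mathbb Q}$ therefore has rank $\dim C$. This space is $\mathfrak n\oplus\mathfrak k$, where $\mathfrak k$ is the annihilator of $\mathfrak n^-$.

It remains to show that $r_C(\mathfrak k)=0$. By Lemma 4.3, it suffices to do this for a component of $X^\circ$. Let $P$ be ample on the compactification of $X$ in (F4). Every prime divisor of this compactification meets $X$. By Proposition 3.1(3), $u_{\mathfrak k}$ vanishes at all valuations above these prime divisors. Pushing forward its approximations gives
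$$u_nP^{N-1}\le\kappa p^{-n}HP^{N-1}\longrightarrow0.\qquad∎$$

## 5. A criterion for density

Let $\widetilde C,\widetilde D$ be lifts with $\dim C+\dim D=N$. Choose a geometric generic point of $\widetilde C\times\widetilde D$, with values in an algebraically closed field $\Omega$. By (F2), the completions of $C_\Omega$ and $D_\Omega$ at its two projections are smooth formal subschemes $\widehat C,\widehat D\subset\widehat T$.

We call the pair of lifts

- *formally transverse* if $\widehat C\cap\widehat D$ has dimension zero;
- *transverse at infinity* if the subspace $\Theta=\{(x,-x)\}\subset\mathfrak n\oplus\mathfrak n$ has $r(\Theta)=N$.

**Theorem 5.1.** *If both conditions hold, the pairs related by a prime-to-$p$ Hecke correspondence are Zariski dense in $C\times D$.*

Put $Y_n=\mathrm{Ig}_n\times\mathrm{Ig}_n$. A *correspondence of level $n$* is an irreducible component of the image of a map $\mathrm{Ig}\to Y_n$, $z\mapsto(z,z\alpha)$, with $\alpha\in G(\mathbb A_f^p)$. It is the finite image of a scheme finite étale over the first factor. By (F3), these correspondences are Zariski dense in $Y_n$.

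### Step 1. Equations adapted to all correspondences

Let $\mathfrak m$ be the maximal ideal of $\widehat C\times\widehat D$. By formal transversality, the ideal of $\widehat C\cap\widehat D$ contains a Frobenius power $\mathfrak m^{[p^a]}$. Put $n=a+1$. Let $V\subset Y_n$ be the image of $\widetilde C\times\widetilde D$, and put $K=k(V)$.

Near the generic point of $V$, choose coordinates $x_j$ and $y_j$ on the two factors as in (F2), using the same basis of $\mathfrak n_0^\vee$. Put $Q_j=x_j/y_j$. Then $(x,Q)$ are étale coordinates on $Y_n$. Along a correspondence, the two groups $A[p^n]$ are isomorphic as trivialized extensions. So each $Q_j$ is locally a $p^n$-th power on its étale parametrization.

Modulo $\mathfrak m^{[p^n]}$, the ring of $\widehat C\times\widehat D$ is $\Omega\otimes_{K^{p^n}}K$. The intersection is cut out by the elements $1\otimes Q_j-Q_j\otimes1$. Its ring is therefore $\Omega\otimes_{K'}K$, where $K'=K^{p^n}(Q_1,\dots,Q_N)$. In this ring $1\otimes x_j^{p^a}=x_j^{p^a}\otimes1$, so $x_j^{p^a}\in K'$.

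Consequently there are functions
$$f_j=x_j^{p^a}-\Phi_j,\qquad \Phi_j\in(\mathcal O_{Y_n,V})^{p^n}[Q_1,\dots,Q_N],$$
that vanish on $V$.

On a smooth fibre $Q=\text{constant}$, and also along any correspondence, $\Phi_j$ is locally a $p^{a+1}$-th power. There we have
$$f_j=(x_j-\Psi_j^p)^{p^a}.\tag{5.1}$$
Since $d(x_j-\Psi_j^p)=dx_j$, the map $f=(f_1,\dots,f_N)$ is quasi-finite on these varieties. In particular, $\{f=0\}$ has dimension at most $N$.

Thus, on every sufficiently small connected affine open $U\subset Y_n$ meeting $V$, the zero set of $f$ is $V\cap U$. It suffices to show that some correspondence meets $V\cap U$. **Assume that none does.**

### Step 2. A uniform estimate

Let $H$ be defined by affine coordinates on $U$. We prove that there is an integer $b$ such that
$$\min_jv(f_j(z))\le bH(z)\tag{5.2}$$
for every correspondence $\Gamma$, every $L$, and every $z\in(\Gamma\cap U)(L)$.

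Let $t=(t_1,\dots,t_N)$. An $L[[t]]$-point of an affine variety has *size at most $\rho$* if each of its coordinates $\sum c_\nu t^\nu$ satisfies $\log|c_\nu|\le\rho\max(1,|\nu|)$. A fixed morphism increases size by at most a constant factor.

Conversely, let $\varphi$ be a fixed unramified morphism of affine varieties. *If $\gamma(0)$ and $\varphi(\gamma)$ have size at most $\rho$, then $\gamma$ has size at most $\kappa\rho$.* To see this, note that the $d\varphi_j$ generate the differentials. This gives polynomial identities
$$z_i'-z_i=\sum_j a_{ij}(z)\big(\varphi_j(z')-\varphi_j(z)\big)+R_i(z,z'-z),$$
where $R_i$ has order at least two in $z'-z$. Substitute $z=\gamma(0)$, $z'=\gamma=z+\varpi w$ and $t=\varpi^3t'$, with $v(\varpi)$ a large multiple of $\rho$. The result is a recursion for the coefficients of $w$ with coefficients in $\mathcal O_L$. So $w\in\mathcal O_L[[t']]$, as required.

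Now take $z\in(\Gamma\cap U)(L)$ and put $\rho=H(z)$. The étale parametrization of $\Gamma$ gives $\gamma\in(\Gamma\cap U)(L[[t]])$ with $\gamma(0)=z$ and $x_j(\gamma)=x_j(z)+t_j$.

**Lemma 5.2.** *The point $\gamma$ has size at most $\kappa\rho$, with $\kappa$ independent of $\Gamma$, $L$ and $z$.*

*Proof.* Let $\gamma_1,\gamma_2$ be its two images in $\mathcal A$. Since $U$ is small, we may assume the following.

- The first projection of $U$ lies in an affine open of $\mathrm{Ig}_n$ on which $x$ is étale.
- This open maps to an affine open of $\mathcal A$ inside a standard chart of a projective embedding of $\overline{\mathcal A}$.
- The second projection maps into an open of $\mathcal A$ that is the complement of a hyperplane section of $\mathcal A^*$.

The estimate for unramified maps, applied to $x$, bounds the size of $\gamma_1$ by $\kappa\rho$. Since $U\to\mathcal A\times\mathcal A$ is unramified, it remains to bound $\gamma_2$.

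Put $t=\varpi^2t'$ and $R=\mathcal O_L[[t']]$, with $v(\varpi)$ a sufficiently large fixed multiple of $\rho$. The ring $R$ is strictly henselian. The size bound makes $\gamma_1$ an $R$-point of $\overline{\mathcal A}$, congruent to the constant point $\gamma_1(0)$ modulo $\varpi(t')$.

Let $\tau_i$ be local equations of the boundary branches at its closed point. The Nullstellensatz gives $v(\tau_i(\gamma_1(0)))\le\kappa\rho\le v(\varpi)$. So each $\tau_i(\gamma_1)$ is a nonzero constant times a unit of $R$. It therefore has roots in $R$ of every order prime to $p$.

By tameness and Abhyankar's lemma, $\gamma_1$ lifts to an $R$-point of the normalization of $\overline{\mathcal A}$ in any Galois cover of prime-to-$p$ level. All lifts over $L[[t]]$ are conjugate, so all of them are $R$-points. By (F4), $\gamma_2$ is then an $R$-point of $\mathcal A^*$.

Its affine coordinates are thus $P_i/P_0$, with $P_i\in R$ and $v(P_0(0))\le\kappa\rho$. Expanding $1/P_0$ gives the bound. ∎

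By the lemma and (5.1),
$$f_j(\gamma)=\big(t_j+b_j-\psi_j(t)^p\big)^{p^a},$$
where $b_j^{p^a}=f_j(z)$, $\psi_j(0)=0$, and $\psi_j$ has size at most $\kappa\rho$.

Put $\beta=\min_jv(b_j)$, and suppose that $\beta>2\kappa\rho$. On the polydisc $v(t)\ge\beta$ we have
$$v\big(\psi(t)^p-\psi(t')^p\big)\ge p\big(v(t-t')-\kappa\rho\big)\ge v(t-t')+\beta-2\kappa\rho.$$
So $t\mapsto(\psi_j(t)^p-b_j)_j$ is a contraction of this polydisc. The series $\gamma$ converges at its fixed point and gives a point of $\Gamma\cap V\cap U$. This contradicts our assumption and proves (5.2).

### Step 3. Siu's inequality

Let $k_1=k(\theta_2,\dots,\theta_N)$ be purely transcendental over $k$. Define the reduced variety
$$Z=\{f_j=\theta_jf_1\text{ for }2\le j\le N\}\subset U_{k_1}.$$
All its components have dimension at least $N+1$. The locus $f_1=0$ is $(V\cap U)_{k_1}$, of dimension $N$. Its complement is the generic fibre of $(f_j/f_1):U[1/f_1]\to\mathbb A^{N-1}$. So $Z$ is integral of dimension $N+1$.

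The map $f$ is dominant on each correspondence meeting $U$. Hence the generic point of such a correspondence is the generic point of a curve in $Z$.

Lift $Z^+\to Y_n$ to $\mathrm{Ig}\times\mathrm{Ig}$ so that some subscheme above $\{f_1=0\}$ dominates $\widetilde C\times\widetilde D$. On $Z^+$, let $u_l$ approximate $u_\Theta$, and put
$$\Delta=\max(0,\operatorname{div}f_1-bH).$$
Transversality at infinity and Lemma 4.3 give $\inf_lu_l^N\Delta>0$. Since $u_l\le\kappa H$, there are rational $\epsilon,\delta>0$ with
$$u_l^N(\Delta-\epsilon H)\ge\delta\quad\text{for all }l.$$

Write $\Delta-\epsilon H=P_1-P_2$ with $P_1,P_2$ nef. Siu's inequality [La, Theorem 2.2.15] says that a difference $E-E'$ of nef divisors in dimension $N+1$ is big if $E^{N+1}>(N+1)E^NE'$. Uniformly in $l$, we have
$$(su_l+P_1)^{N+1}-(N+1)(su_l+P_1)^NP_2\ge(N+1)\delta s^N-O(s^{N-1}).$$
We can therefore fix an integer $s$ such that
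$$E_l=su_l+\Delta-\epsilon H$$
is big for every $l$.

For $l\ge n$, the scheme $Z^+$ maps into one component $U'$ of the preimage of $U$ in $Y_l$. The equations of $Z$ define an irreducible variety in $U'_{k_1}$, by the same argument as before, and $Z^+$ surjects onto it. By (F3), $Z^+$ therefore contains a Zariski dense set of curves lying over correspondences of level $l$.

On each of these curves, $v(f_j)=v(f_1)$ for all $j$, so (5.2) gives $\Delta=0$. Moreover, the two abelian varieties are related by a quasi-isogeny that is the identity modulo $p^l$ on $T_0\oplus T_1$. Proposition 3.1 gives $u_\Theta\le\kappa p^{-l}H$ there. Hence, on these curves,
$$E_l\le(\kappa sp^{-l}-\epsilon)H.$$

For large $l$, the big divisor $E_l$ thus has negative degree on a Zariski dense set of curves. This is impossible, and Theorem 5.1 follows. ∎

## 6. Proof of Theorem A

Fix lifts $\widetilde C$ and $\widetilde D$. For $m\in M(\mathbb Z_p)$, the translate $m\widetilde C$ is another lift of $C$. We show that each transversality condition holds for $(m\widetilde C,\widetilde D)$ on a dense open set of $m$. Theorem 5.1 then applies.

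Assume first that $\mathfrak X$ is irreducible.

**Formal transversality.** This fails exactly when $m\widehat C\subset\widehat D$, which is a closed condition. Suppose it fails on a coset $m_0M_0$ of an open subgroup.

The Zariski closure of $\bigcup_{m\in M_0}m\widehat C$ has a positive-dimensional component that is stable under an open subgroup of $M(\mathbb Z_p)$. Chai's rigidity theorem [Ch2] says that an integral closed formal subscheme of a formal torus, stable under an open subgroup of the scalars $\mathbb Z_p^\times$, is a subtorus. So $\widehat D$ contains the subtorus attached to a nonzero $M$-submodule of $\mathfrak n$. By irreducibility this subtorus is $\widehat T$, which is absurd.

**Transversality at infinity.** For $\phi\in\operatorname{End}(\mathfrak n)$, put $\Theta_\phi=\{(\phi x,-x):x\in\mathfrak n\}$. Using the rank function of $\widetilde C\times\widetilde D$, define the closed set
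$$\mathcal S=\{\phi:r(\Theta_\phi)\le N-1\}.$$
By Proposition 3.1(1), transversality at infinity fails for $m$ exactly when $\operatorname{Ad}(m)^{-1}\in\mathcal S$.

*The set $\mathcal S$ is closed under addition.* Let $\phi_1,\phi_2\in\mathcal S$. On $\widetilde C\times\widetilde C\times\widetilde D$, consider
$$W_1=\{(\phi_1x,y,-x):x,y\in\mathfrak n\},\qquad W_2=\{(y,\phi_2x,-x):x,y\in\mathfrak n\}.$$
By Lemmas 4.2 and 4.4, each has rank at most $N$, while $W_1+W_2=\mathfrak n^{\oplus3}$ has rank $N+1$. So
$$W_1\cap W_2=\{(\phi_1x,\phi_2x,-x)\}$$
has rank at most $N-1$. Restrict to the diagonal of $\widetilde C\times\widetilde C$. Lemma 4.3 gives $\phi_1+\phi_2\in\mathcal S$.

Being closed, $\mathcal S$ is therefore a $\mathbb Z_p$-module. Suppose it contains the image of a nonempty open subset of $M(\mathbb Z_p)$. Such a subset is Zariski dense in $M$, so $\mathcal S$ contains a nonzero multiple of every element in the linear span of $\operatorname{Ad}M$. By Burnside's theorem, this span is $\operatorname{End}(\mathfrak n)$.

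Choose a line $\ell\subset\mathfrak n$ with $r_C(\ell)=1$ and a hyperplane $W$ with $r_D(W)=N-1$. They exist because, by submodularity, a subspace of less than full rank gains rank on adding some single vector. Then $\mathcal S$ contains a map $\phi$ with kernel $W$ and image $\ell$. But submodularity gives
$$r(\Theta_\phi)\ge r(\ell\oplus\mathfrak n)+r(0\oplus W)-r(0\oplus\mathfrak n)=N,$$
a contradiction.

**Hilbert modular surfaces.** Let $F$ be the real quadratic field, with $p=\mathfrak p_1\mathfrak p_2$. Then $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$, and $\operatorname{Ad}M$ spans the diagonal matrices. By functoriality, $\xi_A$ has two components $\xi_1,\xi_2$.

The two arguments above apply, with $\ell=\mathfrak n_1$ and $W=\mathfrak n_2$, once we know the following claim. *On every ordinary curve and for each $i$, we have $r(\mathfrak n_i)=1$, and the coordinate $q_i$ is nonconstant.*

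Let $A/K$ be the corresponding abelian surface over a global field. If $r(\mathfrak n_i)=0$, then the Galois-invariant function $\|\xi_i\|$ vanishes at every place. In this case let $A_n$ be the quotient of $A$ by the multiplicative part of $A[\mathfrak p_i^n]$.

If $q_i$ is constant, the connected–étale sequence of $A[\mathfrak p_i^n]$ splits over $K^{\rm sep}$. The splitting is unique, so it descends to $K$. In this case let $A_n$ be the quotient by the étale part.

In both cases, Proposition 3.1 gives $h(A_n)\le\kappa h(A)$ at every place. The $A_n$ thus define $K$-points of bounded height on finitely many Hilbert modular surfaces. By Northcott's theorem, two of them are isomorphic.

We obtain an $\mathcal O_F$-linear endomorphism whose kernel is nontrivial and either multiplicative or étale of $p$-power order. It does not lie in $F$, so $A$ has complex multiplication. By Grothendieck's theorem, $A$ is geometrically isogenous to a constant abelian variety. Being ordinary, it is then isotrivial. This contradiction proves the claim and Theorem A. ∎

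## 7. Proof of Theorem C

Put $c=\dim C$ and $d=\dim D$. By Theorem A we may assume $c,d\ge2$. In the three cases, $M$ acts on $\mathfrak n$ and on $\mathfrak n^\vee$ respectively as

1. the full general linear group;
2. the connected similitude group of a quasi-split quadratic form;
3. $\mathrm{GL}_g$, up to isogeny, on a symmetric square.

### A second rank function

For $W\subset\mathfrak n^\vee$, let $\widehat r_C(W)$ be the codimension in $\widehat C$ of the locus where $q_\chi=1$ for all integral $\chi\in W$.

**Lemma 7.1.** *The function $\widehat r_C$ is a rank function, and $\widehat r_C(\mathfrak n^\vee)=c$.*

*Proof.* Only semicontinuity and submodularity need proof. Changing $\chi$ modulo $p^b$ changes $q_\chi$ modulo $\mathfrak m^{p^b}$. For large $b$ this cannot raise the dimension of the locus, by Nakayama's lemma applied with a system of parameters.

Let $K=k(C)^{\rm sep}$, and let $K_n(W)$ be generated over $K^{p^n}$ by representatives of the Kummer classes $q_\chi$ with $\chi\in W$ integral. As in Step 1 of §5, $[K:K_n(W)]$ is the length of the locus modulo $\mathfrak m^{[p^n]}$. Hence
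$$\widehat r_C(W)=\lim_n\tfrac1n\log_p[K_n(W):K^{p^n}].$$
Any lattice of integral characters spanning $W$ gives the same limit. Submodularity now follows from the inequality $[K'K'':K'']\le[K':K'\cap K'']$ for fields. ∎

### Generic position

**Lemma 7.2.** *Let $E$ be $\mathfrak n$ or $\mathfrak n^\vee$, and let $r$ be a rank function on $E$ with $r(E)=e\in\{c,d\}$. Let $W\subset E$ be an $e$-dimensional subspace stable under a Borel subgroup of $M$. Then $r(mW)=e$ on a dense open subset of $M(\mathbb Z_p)$.*

*Proof.* We choose below a full flag $W_i$ with $W_e=W$. By semicontinuity, all the functions $m\mapsto r(mW_i)$ are locally constant on a dense open set. After translating, we may assume they are constant near $m=1$, and must show $r(W_e)=e$. All translates below are by elements near $1$.

Put $j_i=r(W_i)-r(W_{i-1})$. These are nonnegative integers with sum $e$. Suppose that $W_b/W_{a-1}$ is irreducible under the Lie algebra of the common stabilizer of $W_{a-1}$ and $W_b$. Then
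$$j_a\ \ge\ \frac{j_a+\dots+j_b}{b-a+1}\ \ge\ j_b.\tag{7.1}$$
Indeed, $b-a+1$ translates of $W_a$ span $W_b$. By submodularity, each adds at most $j_a$ to the rank. Dually, $b-a+1$ translates of $W_{b-1}$ intersect in $W_{a-1}$, and each lowers the rank by at least $j_b$.

*Case 1.* For any flag, (7.1) gives $j_1\ge\dots\ge j_N$. So $j_i=0$ for $i>e$.

*Case 2.* Put $a=\min(c,d)<N/2$. Choose the flag with $W_i$ isotropic and $W_{N-i}=W_i^\perp$ for $i\le a$. The quadratic space $W_{N+1-a}/W_{a-1}$ has dimension at least three, so it is irreducible. Let $\bar j$ be the average of $j_a,\dots,j_{N+1-a}$. Then (7.1) gives
$$j_1\ge\dots\ge j_a\ge\bar j\ge j_{N+1-a}\ge\dots\ge j_N.$$
Suppose $r(W_e)<e$. If $e=a$, then $j_a=0$, so all later jumps vanish and $r(E)<e$. If $e=N-a$, then $j_{e+1}\ge1$, so $r(W_{e+1})\ge e+1$. Both are impossible.

*Case 3, with $e=2$.* Take $W_1=\langle v_1^2\rangle$, $W_2=\langle v_1^2,v_1v_2\rangle$ and $W_3=\operatorname{Sym}^2\langle v_1,v_2\rangle$. Applying (7.1) to $E$ gives $j_1\ge1$.

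If $r(W_2)<2$, then $j_1=1$ and $j_2=0$. Applying (7.1) to $W_3$ gives $j_3=0$. The translates of $W_3$ under the stabilizer of $v_1$ span $E$. So $r(E)=r(W_1)=1$, a contradiction.

*Case 3, with $e=N-2$.* View $E$ as a space of symmetric bilinear forms $B$. Define $W_{N-1},W_{N-2},W_{N-3}$ by imposing successively
$$B(v,v)=0,\qquad B(v,v')=0,\qquad B(v',v')=0.$$
Applying (7.1) to $E$ gives $j_N=0$. If $r(W_{N-2})<e$, then $j_{N-1}\ge1$. Applying (7.1) to $E/W_{N-3}$ gives $j_{N-2}\ge1$.

Let $W'\subset W_{N-1}$ be nonzero. After moving $v'$ slightly, we have $W'\not\subset W_{N-3}$. Then $W'\cap W_{N-2}$ or $W'\cap W_{N-3}$ is a hyperplane in $W'$ of smaller rank, by submodularity. Induction gives $r(W_{N-1})\ge N-1$, a contradiction. ∎

### Twisting by a $p$-power isogeny

The group $M$ is quasi-split, so it has a regular dominant cocharacter $\lambda$ over $\mathbb Q_p$. Choose an eigenbasis $e_1,\dots,e_N$ of $\mathfrak n$ with weights $a_1\ge\dots\ge a_N$, scaled so that the dual basis is integral. In each of our cases, inspection of the weights gives
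$$a_c>a_{c+1},\qquad a_d>a_{d+1}.$$

By Lemmas 4.4, 7.1 and 7.2, we can choose the lifts so that
$$r_C\langle e_i:i\le c\rangle=c,\qquad r_D\langle e_i:i>c\rangle=d,\tag{7.2}$$
$$\widehat r_C\langle e_i^\vee:i>d\rangle=c,\qquad \widehat r_D\langle e_i^\vee:i\le d\rangle=d.\tag{7.3}$$

For a large even integer $s$, put $t=s(a_c+a_{c+1})/2$ and $m=\lambda(p)^s\mu(p)^{-t}$. This element multiplies $e_i$ by $p^{sa_i-t}$. The translate $m\widetilde C$ is a lift of a $c$-dimensional subvariety $C'\subset X^\circ$. We check both conditions of Theorem 5.1 for $(m\widetilde C,\widetilde D)$.

**Transversality at infinity.** By Proposition 3.1(1), we need $r(\Theta_{\operatorname{Ad}m^{-1}})=N$ on $\widetilde C\times\widetilde D$. This subspace is spanned by the vectors $(e_i,-p^{sa_i-t}e_i)$. As $s\to\infty$, it converges to
$$\langle e_i:i\le c\rangle\oplus\langle e_i:i>c\rangle.$$
The limit has rank $N$ by (7.2). Semicontinuity gives the assertion.

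**Formal transversality.** Suppose this fails. Let $L$ be the completed algebraic closure of a Laurent series field over $\Omega$. Then $\widehat{C'}\cap\widehat D$ has a nontrivial $\mathcal O_L$-point. Since it is based at the generic point and $\mathcal O_L$ is perfect, it is the translate by $m$ of a nontrivial point $z$ of $\widehat C$.

Let $b_i=v(q_i(z)-1)$, where $q_i=q_{e_i^\vee}$. By functoriality of Serre–Tate coordinates, the corresponding valuations for $mz$ are $b_i'=p^{sa_i-t}b_i$. By (7.3), there is a constant $\kappa\geq 1$, independent of $s$, such that
$$\min_{i>d}b_i\le\kappa\min_ib_i,\qquad \min_{i\le d}b_i'\le\kappa\min_ib_i'.$$
Put $\beta=\min_ib_i$, which is positive and finite. Then
$$p^{sa_d-t}\beta\le\min_{i\le d}b_i'\le\kappa\min_{i>d}b_i'\le\kappa^2p^{sa_{d+1}-t}\beta.$$
This is impossible for large $s$.

So isogenous pairs are dense in $C'\times D$. The perfection of $\widetilde C$ has integral surjections onto both $C$ and $C'$, and the two images of any point are isogenous. Hence isogenous pairs are dense in $C\times D$. ∎

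## 8. Proof of Proposition D

Let $\mathcal O=\mathbb Z[\zeta_5]$, and write $p=\mathfrak p\bar{\mathfrak p}\mathfrak q\bar{\mathfrak q}$. The Jacobian of $y^2=x^5-1$ is ordinary and has an action of $\mathcal O$. Twisting this action by the automorphisms of $\mathcal O$ gives all four CM types.

Choose twists $J_1,J_2$ whose $\mathfrak p$-divisible groups are both étale, with $J_1[\mathfrak q^\infty]$ étale and $J_2[\mathfrak q^\infty]$ multiplicative. By Serre–Tate theory, deforming $J_1^4\times J_2^4$ with its polarization and $\mathcal O$-action amounts to deforming $(\mathbb Q_p/\mathbb Z_p)^4\times\mu_{p^\infty}^4$.

The corresponding component of the PEL moduli space therefore has a generically ordinary image $D\subset\mathcal A_{16}$ of dimension $16$. Every $A$ in this component has $A[\mathfrak p^\infty]$ étale.

Fix an ordinary elliptic curve $E/k$, and let $C$ be the locus of products $E\times B$ with $B\in\mathcal A_{15}$. Then
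$$\dim C+\dim D=120+16=\dim\mathcal A_{16}.$$

An isogenous pair would give a nonzero map $E\to A$ with $A\in D$, and hence a nonzero $\mathcal O$-linear map $\mathcal O\otimes E\to A$. The algebra $\mathbb Q(\zeta_5)\otimes\operatorname{End}^0(E)$ is a field, since $\mathbb Q(\zeta_5)$ has no imaginary quadratic subfield. So $\mathcal O\otimes E$ has no nonzero proper $\mathcal O$-stable abelian subvariety, and the map has finite kernel.

But $(\mathcal O\otimes E)[\mathfrak p^\infty]=E[p^\infty]$ has dimension one, while $A[\mathfrak p^\infty]$ is étale. This is a contradiction. ∎
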